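\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem*{cor}{Corollary}
\newtheorem*{prob}{Problem}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}

\title[3-Manifolds with positive Ricci curvature]{Total scalar curvature and Busemann functions of 3-manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a complete metric of positive Ricci curvature on $\R^3$ whose total scalar curvature on large balls of radius $r$ is at least $cr^2/\log^2 r$, so the linear bound asked for by Yau fails by almost a full power of $r$. A second metric shows that Busemann functions need not be proper in dimension $3$.
\end{abstract}
\maketitle

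\section{\bf Introduction}

It is natural to ask how much curvature a large ball can hold in a complete manifold with nonnegative Ricci curvature. For noncompact surfaces, the Cohn-Vossen inequality gives $\int K\le 2\pi$. In higher dimensions there is an answer when the sectional curvature is nonnegative.

\begin{theorem}[Petrunin \cite{P}]\label{thm1}
If $M^n$ is complete with nonnegative sectional curvature, then $\int_{B_p(r)}\Scal\le C(n)r^{n-2}$ for all $p$ and $r$.
\end{theorem}

For 3-manifolds with nonnegative Ricci curvature, linear growth of this integral is known under further hypotheses. Zhu \cite{Z} proved it when there is a pole. Munteanu and Wang \cite{MW} proved it, with the sharp constant $8\pi$, when the scalar curvature lies between two positive constants. Xu \cite{X} and Chen, Xu and Zhang \cite{CXZ} obtained weighted versions on nonparabolic manifolds.

Our constructions resemble the deformation, due to Ehrlich \cite{E}, with which Liu \cite{L} classified noncompact 3-manifolds with nonnegative Ricci curvature. Liu changes the metric conformally, using a power of a distance function. One term in the new curvature has a good sign and dominates the others. The loss of curvature is confined to a chosen region, and minimizers are forced to pass through that region. We apply our deformations to very thin convex hypersurfaces. The main result is the following.

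\begin{theorem}\label{thm2}
There are a smooth complete metric on $\R^3$ with positive Ricci curvature and a constant $c>0$ such that, for every $p$ and all sufficiently large $r$,
$$\int_{B_p(r)}\Scal\ \ge\ \frac{c\,r^2}{\log^2 r}.$$
\end{theorem}

Yau asked the following question in \cite[Problem 9]{Y}. He also asked it for the higher symmetric functions of the Ricci tensor, where Yang \cite{Ya} found counterexamples.

\begin{prob}
If $M^n$ is complete with $\Ric\ge0$, is $r^{2-n}\int_{B_p(r)}\Scal$ bounded as $r\to\infty$?
\end{prob}

\begin{cor}
The answer is negative for every $n\ge3$. It remains negative if $r^{2-n}$ is replaced by $r^{2-n-\tau}$ with any $\tau<1$. Moreover, there is no bound $\int_{B_p(1)}\Scal\le C(n)$ for manifolds with $\Ric\geq 0$ (compare \cite{N}).
\end{cor}

\noindent\emph{Proof of the corollary.}
Take the product of the metric in Theorem \ref{thm2} with $\R^{n-3}$. A ball of radius $2r$ contains a product of balls of radius $r$, so its total scalar curvature is at least $c'r^{n-1}/\log^2r$. The last assertion follows by rescaling these balls to radius one.
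\qed

\medskip

The author recalls, but could not confirm, a 2026 announcement by Hao and Zhu of an example in which Yau's quantity is unbounded. We therefore claim no priority for unboundedness alone. We know of no earlier example in which the bound fails by a power of $r$. We do not determine whether growth faster than $r^2$ is possible.

The proof lengthens a curve by changing the metric over a very long range of small scales around it. This reverses the drawstrings of Lee, Naber and Neumayer \cite{LNN} and of Kazaras and Xu \cite{KX}, which shorten a curve under a scalar curvature bound. The use of one concave warping function to compensate for a decreasing one goes back to Nabonnand \cite{Nb}.

Our second result concerns the Busemann function at a point,
$$b_p(x)=\lim_{r\to\infty}\big(r-d(x,\partial B_p(r))\big).$$
It is proper when the sectional curvature is nonnegative \cite{CG}. Shen \cite{S1} drew topological conclusions from properness under weaker curvature conditions, which raised the question whether it always holds for $\Ric\ge0$. It does for Euclidean volume growth \cite{S2} and for linear volume growth \cite{So}. Pan and Wei \cite{PW} gave counterexamples for $n\ge4$, leaving dimension $3$ open. Recall that the curvature operator is \emph{$2$-positive} if its two smallest eigenvalues have positive sum. This implies $\Ric>0$, and is equivalent to it for $n=3$.

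\begin{theorem}\label{thm3}
For every $n\ge3$ there is a complete metric on $\R^n$ with $2$-positive curvature operator such that, for every $p$, the function $b_p$ is unbounded below and is not proper.
\end{theorem}

Some authors use instead the supremum of the Busemann functions of all rays from $p$. That function is at most $b_p$, so the same conclusion holds for it.

\section{\bf Proof of Theorem \ref{thm2}}

The manifold will be a hypersurface of revolution over a surface. We first give a criterion for its Ricci curvature to be positive. Let $(U,\bar g)$ be a surface with Gaussian curvature $K$, and let $F>0$ be a smooth function on $U$. Put
$$S=-\frac{\bar\nabla^2F}{F},\qquad T=S+K(\bar g+dF^2),\qquad m=|\bar\nabla F|.$$

\begin{lemma}\label{lem1}
Suppose that $S$ and $T$ are positive definite and that $\varepsilon>0$ is a regular value of $F$. Then
$$\{(x,z)\in U\times\mathbb C:\ |z|^2+\varepsilon^2=F(x)^2\}$$
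has positive Ricci curvature in the metric induced by $\bar g+|dz|^2$. Writing $z=\rho e^{i\theta}$ and $N^2=\rho^2+F^2m^2$, we have
\begin{equation}\label{scal}
\Scal\ge\frac{\varepsilon^2m^2}{N^4},\qquad dV=N\,dA_{\bar g}\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
The defining function $\frac12(|z|^2+\varepsilon^2-F^2)$ has gradient of length $N>0$ and Hessian $|dz|^2-dF^2+F^2S$. Suppose first that $\rho>0$. The unit vector $e$ tangent to the circle is a principal direction with curvature $1/N$. By reflection symmetry it is also an eigenvector of $\Ric$.

Since $\rho\,d\rho=F\,dF$, the metric and the second fundamental form on $e^\perp$ are
$$\hat g=\bar g+d\rho^2=\bar g+\frac{F^2}{\rho^2}dF^2,\qquad A=\frac1N\Big(\frac{\varepsilon^2}{F^2}d\rho^2+F^2S\Big)>0 .$$
Thus $dA_{\hat g}=(N/\rho)\,dA_{\bar g}$, which gives the formula for $dV$. It also shows that the ambient sectional curvature of $e^\perp$ is $\rho^2K/N^2$. By the Gauss equation,
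$$\Ric|_{e^\perp}=\Big(\frac{\rho^2K}{N^2}+{\det}_{\hat g}A\Big)\hat g+\frac AN,\qquad \Ric(e,e)=\frac{\tr_{\hat g}A}{N}.$$
Hence
$$N^2\Ric|_{e^\perp}\ \ge\ \big[F^2S+K(\rho^2\bar g+F^2dF^2)\big]+\frac{\varepsilon^2}{F^2}d\rho^2 .$$
The bracket is at least $F^2S$ where $K\ge0$. As $\rho\le F$, it is at least $F^2T$ where $K\le0$. So over a compact subset of $U$, both $\Ric|_{e^\perp}$ and $A$ are bounded below by a fixed positive multiple of $\hat g$. By continuity, $\Ric>0$ also where $\rho=0$. Finally, $\Scal\ge\Ric(e,e)$ and $\tr_{\hat g}d\rho^2=F^2m^2/N^2$, which gives (\ref{scal}).
\end{proof}

Next we choose the undeformed data. From now on $D$, $\Delta$ and $I$ denote the Euclidean derivative, Laplacian and metric. On $\R^2$ put
$$a=\sqrt{1+x_2^2},\qquad s=\frac{x_1}{a},\qquad f=1-ae^{-s},\qquad Y=\{f\ge0\}=\{x_1\ge a\log a\}.$$
On $Y$ we have $s\ge0$, $0\le f<1$, $Df\ne0$, $|x_2|\le\max(3,x_1)$, and
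$$-D^2f=\frac{e^{-s}}{a}(dx_1-s\,da)^2+\frac{(1+s)e^{-s}}{a^{3}}dx_2^2>0 .$$
The first derivatives are $f_{x_1}=e^{-s}$ and $f_{x_2}=-(1+s)e^{-s}x_2/a$. So $|Df|\le(2+s)e^{-s}$, and this bound decreases in $s$. Also $se^s\ge x_1$ on $Y$, with equality on $\partial Y$. It follows that for large $x_1$,
\begin{equation}\label{grad}
|Df|\le\frac{3\log^2x_1}{x_1}\ \text{ on }Y,\qquad |Df|\ge\frac{\log^2x_1}{2x_1}\ \text{ on }\partial Y .
\end{equation}

Fix a large integer $j_0$. We deform the data separately in each of the compact sets $Q_j=Y\cap\{j\le x_1\le j+\frac12\}$, $j\ge j_0$. Put
$$\lambda=\frac{3\log^2j}{j},\qquad \mu=2\lambda^2<1,$$
so that $|Df|\le\lambda$ on $Q_j$. Choose a smooth function $\chi(x_1)$ with $0\le\chi\le\mu^{-1}-1$, which is positive exactly on $(j,j+\frac12)$ and equals $\mu^{-1}-1$ on $I_j=[j+\frac18,j+\frac38]$. For small $\delta>0$ define
$$v=1+\chi\,(1-f^\delta),\qquad F=fv,\qquad \bar g=e^{2\varphi}I,\qquad \varphi=\Phi(v)=\frac12\log\frac{(1+\mu)v}{1+\mu v}.$$
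Where $\chi=0$ we have $F=f$ and $\bar g=I$. Everywhere on $Q_j$,
\begin{equation}\label{Phi}
1\le v\le\mu^{-1},\qquad 1\le e^{2\varphi}\le\mu^{-1},\qquad v\Phi'(v)=\frac1{2(1+\mu v)} .
\end{equation}
The part of $\partial Y$ over $I_j$ is stretched by a factor comparable to $1/\lambda$, however small $\delta$ is.

\begin{lemma}\label{lem2}
If $\delta$ is small enough, then $S$ and $T$ are positive definite on $Q_j\cap\{f>0\}$.
\end{lemma}

\begin{proof}
The constants in this proof may depend on $j$ and $\chi$, but not on $\delta$ or on the point. Put
$$\beta=\delta\chi f^\delta,\qquad \eta=\delta+(1-f^\delta)(|\chi'|+|\chi''|),\qquad P=df^2,\qquad P^\perp=|Df|^2I-P .$$
Then $\beta=O(\delta)$, $\eta=O(1)$, and $P,P^\perp\ge0$. We may assume that $\beta<1$. Differentiation gives
\begin{align*}
Dv&=-\frac\beta fDf+O(\eta), & D^2v&=(1-\delta)\frac{\beta}{f^2}P+O(\eta/f),\\
DF&=(v-\beta)Df+O(\eta f), & D^2F&=vD^2f-(1+\delta)\frac\beta fP+O(\eta).
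\end{align*}
Consequently
$$\Delta\varphi=\frac{\beta|Df|^2}{f^2}\big((1-\delta)\Phi'+\beta\Phi''\big)+O(\eta/f).$$
We insert these in the formulas for a conformal change,
$$\bar\nabla^2F=D^2F-d\varphi\otimes dF-dF\otimes d\varphi+\langle D\varphi,DF\rangle I,\qquad K=-e^{-2\varphi}\Delta\varphi .$$
The result is
\begin{align*}
S&=-\frac{D^2f}{f}+\frac{\beta}{f^2}(s_1P^\perp+s_2P)+O(\eta/f),\\
T&=-\frac{D^2f}{f}+\frac{\beta}{f^2}(t_1P^\perp+t_2P)+O(\eta/f).
\end{align*}
Here, with $\omega=e^{-2\varphi}(v-\beta)^2|Df|^2$,
\begin{align*}
s_1&=\Big(1-\frac\beta v\Big)\Phi', & t_1&=s_1-(1-\delta)\Phi'-\beta\Phi'',\\
s_2&=\frac{1+\delta}{v}-s_1, & t_2&=s_2-(1+\omega)\big((1-\delta)\Phi'+\beta\Phi''\big).
\end{align*}

By (\ref{Phi}), $s_1=\Phi'+O(\delta)$ and $s_2\ge\frac1{2v}+O(\delta)$. The leading terms of $t_1$ cancel, but $v\Phi'$ is decreasing, so
$$t_1=\delta\Phi'-\frac\beta v(v\Phi')'\ge\delta\Phi' .$$
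Next, $\omega\le\lambda^2v(1+\mu v)\le\mu v$ and $1/v=2(1+\mu v)\Phi'$. Therefore
$$t_2=(2\mu v-\omega)\Phi'+O(\delta)\ge\frac\mu4+O(\delta).$$
Thus all four coefficients are at least $c\delta$. Since $-D^2f$ and $|Df|$ have positive lower bounds on $Q_j$, both $fS$ and $fT$ are at least
\begin{equation}\label{low}
\big(c_0-C\eta+c\,\delta^2\chi f^{\delta-1}\big)I
\end{equation}
for some positive constants $c_0,c,C$.

If $C\eta<c_0$, we are done. Otherwise, for small $\delta$, both $1-f^\delta$ and $|\chi'|+|\chi''|$ are at least some $c_1\in(0,1)$. The derivatives of $\chi$ vanish at its zeros, so by compactness $\chi\ge c_2>0$ at such points. For $\delta\le\frac12$ we get
$$\delta^2\chi f^{\delta-1}\ge c_2\,\delta^2(1-c_1)^{-1/(2\delta)},$$
which tends to infinity as $\delta\to0$. So (\ref{low}) is positive in this case too.
\end{proof}

As $\delta\to0$, the pair $(\varphi,F)$ converges smoothly to $(0,f)$ on compact subsets of $Q_j\cap\{f>0\}$. Meanwhile $\varphi$ stays bounded and $F\to f$ uniformly. We can therefore fix $\delta=\delta_j$ so that Lemma \ref{lem2} applies, $\beta<1$, and the following hold on $Q_j$:
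\begin{enumerate}
\item[(a)] $F\le2$, and on the line $x_2=0$ we have $e^\varphi\le2$ and $|DF|\le2$;
\item[(b)] the $\bar g$-length of each segment $Y\cap\{x_1=\text{const}\}$ exceeds its Euclidean length by at most $1$.
\end{enumerate}
Doing this for all $j$, and keeping $(\bar g,F)=(I,f)$ elsewhere, we obtain smooth data on the interior of $Y$. The function $F$ is $C^1$ up to $\partial Y$, where $DF=vDf$. Since $F_{x_2}=(v-\beta)f_{x_2}$, it is strictly decreasing in $|x_2|$.

Now let $\varepsilon(x_1)\in(0,\frac14]$ be a smooth function which equals a constant $\varepsilon_j$ near $[j,j+\frac12]$, and equals $\varepsilon_{j_0}$ for $x_1\le j_0$. We interpolate between consecutive constants with a fixed cutoff function. If each $\varepsilon_j$ is small enough, then $|\varepsilon'|\le1$ and $|\varepsilon''|I<-D^2f$ on $Y$. Define
$$M=\{(x,z)\in Y\times\mathbb C:\ |z|^2+\varepsilon(x_1)^2=F(x)^2\},$$
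with the metric induced by $\bar g+|dz|^2$.

On the curve $F=\varepsilon$ we have $D(F-\varepsilon)\ne0$. Indeed $F_{x_2}\neq0$ there if $x_1\ge j_0$, and $D(F-\varepsilon)=Df$ otherwise. So $M$ is a smooth hypersurface lying over the interior of $Y$. It is closed in $\R^4$ and $\bar g\ge I$, so it is complete. The region $\{F\ge\varepsilon\}$ is homeomorphic to a closed half-plane, and $M$ is obtained by rotating this region about its boundary. Hence $M$ is diffeomorphic to $\R^3$.

Over each $Q_j$ the Ricci curvature is positive by the two lemmas. Elsewhere, $M$ is a level set in Euclidean space of
$$\sqrt{|z|^2+\varepsilon(x_1)^2}-f(x).$$
By convexity of the norm, the Hessian of this function on a vector $(\xi,\zeta)$ is at least $-D^2f(\xi,\xi)-|\varepsilon''|\xi_1^2$. This is positive if $\xi\neq0$. If $\xi=0$ and $\zeta\ne0$, the Hessian is positive because $\varepsilon>0$. So this part of $M$ has positive sectional curvature.

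We now estimate the scalar curvature. Let $\Gamma_j$ be the part of $\partial Y$ over $I_j$, and let
$$E_j=\{x\in Y:\ x_1\in I_j,\ \varepsilon_j<F<2\varepsilon_j\}.$$
On $\Gamma_j$ we have $v=\mu^{-1}$, so $|DF|=|Df|/\mu$ and $m^2\le2\lambda^2/\mu=1$. If $\varepsilon_j$ is small, then on $E_j$ we have $m^2\le2$ and thus $N^2\le12\varepsilon_j^2$. Note that $m^2dA_{\bar g}=|DF|^2dx$. By (\ref{scal}) and the coarea formula, the integral of $\Scal$ over the part of $M$ above $E_j$ is at least
$$2\pi\int_{E_j}\frac{\varepsilon_j^2|DF|^2}{N^3}\,dx\ \ge\ \frac{\pi}{12\sqrt3}\cdot\frac1{\varepsilon_j}\int_{\varepsilon_j}^{2\varepsilon_j}\int_{\{F=t,\ x_1\in I_j\}}|DF|\,d\ell\,dt .$$
As $\varepsilon_j\to0$, the right side tends to $\frac{\pi}{12\sqrt3\,\mu}\int_{\Gamma_j}|Df|\,d\ell$. The length of $\Gamma_j$ is at least $\frac12$. So by (\ref{grad}), if each $\varepsilon_j$ is small enough,
\begin{equation}\label{slab}
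\int_{M\cap\{j\le x_1\le j+1\}}\Scal\ \ge\ \frac{c\,j}{\log^2j},
\end{equation}
where $c>0$ does not depend on $j$.

It remains to bound distances. Take a point of $M$ with $x_1\geq j_0$. First move along its circle until $z\ge0$, which costs at most $2\pi$. Then move to $x_2=0$, keeping $x_1$ fixed. Along this path $\rho$ is monotone and at most $2$, so by (b) its length is at most $x_1+3$. Finally follow the curve $x_2=0$, $z>0$ back to $x_1=j_0$. On this curve $F\ge f>\frac12$, so by (a) its speed with respect to $x_1$ is bounded by an absolute constant.

Hence there is a constant $C$ such that, for every $p$ and all large $r$, the ball $B_p(Cr)$ contains $M\cap\{j_0\le x_1\le r\}$. Summing (\ref{slab}) over $j_0\le j\le r-1$ proves Theorem \ref{thm2}.
\qed

\section{\bf Proof of Theorem \ref{thm3}}

This time the deformation serves to steer minimizers, as it does in \cite{L}. We make the metric slightly shorter in one narrow range of directions, and this draws the rays toward it.

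Let $(r,\theta)$ be polar coordinates on $\R^2$. Let $Y$ now be the sector $0\le\theta\le\alpha$, where $\alpha=\frac{3\pi}4$. With the linear functions $u=r\sin\theta$ and $v=r\sin(\alpha-\theta)$, put
$$F=\frac{uv}{u+v}=r\,h(\theta).$$
The function $h$ is smooth on $[0,\alpha]$ and positive in the interior, with $h(\alpha)=0$ and $h'(\alpha)=-1$. Write $\xi_r,\xi_\theta$ for the components of a vector $\xi$ in the orthonormal polar frame. Since $-D^2F=2(v\,du-u\,dv)^2/(u+v)^3$, we have $-D^2F(\xi,\xi)=k(\theta)\xi_\theta^2/r$ with $k$ smooth and positive on $[0,\alpha]$.

Consider the complete convex hypersurface
$$M=\{(x,z)\in Y\times\R^{n-1}:\ 1+|z|^2=F(x)\},$$
with induced metric $g_0$. On $M$ we have $rh\ge1$. The outer unit normal is $\nu=(-DF,2z)/N$, where
\begin{equation}\label{N}
N^2=|DF|^2+4|z|^2\le Crh .
\end{equation}
For a tangent vector $w=(\xi,\zeta)$, the tangency condition and the second fundamental form are
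\begin{equation}\label{A}
h\xi_r+h'\xi_\theta=2\langle z,\zeta\rangle,\qquad NA(w,w)=2|\zeta|^2+\frac kr\xi_\theta^2 .
\end{equation}
It follows that $A>0$, so $M$ is diffeomorphic to $\R^n$.

Let $\kappa_1\le\dots\le\kappa_n$ be the principal curvatures. The tangent vectors with $\xi=0$ form a space of dimension at least $n-2$. Hence
$$\frac2N\le\kappa_3\le\kappa_n\le\frac CN .$$
If $\theta$ lies in a compact subinterval of $(0,\alpha)$, the first equation in (\ref{A}) gives $|w|^2\le C(\xi_\theta^2+r|\zeta|^2)$. The second then gives
\begin{equation}\label{k1}
\kappa_1\ge\frac{c}{rN},
\end{equation}
where $c>0$ depends on the subinterval.

Choose a smooth function $\psi(\theta)$ with $\psi=0$ on $[0,\frac\pi{16}]$ and $\psi'>0$ on $(\frac\pi{16},\alpha]$. For $0<t\le1$ consider the complete metric $g=e^{2t\psi}g_0$.

\begin{lemma}
For small $t$, the curvature operator of $g$ is $2$-positive.
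\end{lemma}

\begin{proof}
On $M$ we have $\nabla^2\psi=D^2\psi-\psi_\nu A$, where $\psi_\nu=-\psi'h'/(rN)$. Also $|D^2\psi|+|D\psi|^2\le C/r^2$. By the formula for a conformal change, $e^{2t\psi}$ times the curvature operator of $g$ differs by $O(t/r^2)$ from an operator with eigenvalues
$$\kappa_i\kappa_j+t\psi_\nu(\kappa_i+\kappa_j),\qquad i<j .$$
Let $\Sigma$ be the sum of two of these eigenvalues. At least one of the two has $j\ge3$.

For $\theta$ near $\alpha$ we have $-\psi'h'\ge c>0$. By (\ref{N}),
$$\Sigma\ge t\psi_\nu\kappa_3\ge\frac{2ct}{rN^2}\ge\frac{c't}{r^2h}.$$
Since $h(\alpha)=0$, this dominates the error when $\theta\ge\alpha-d$, for some $d>0$ independent of $t$.

For $\frac\pi{16}\le\theta\le\alpha-d$, (\ref{k1}) gives
$$\Sigma\ge\kappa_1\kappa_3-\frac{Ct}{rN^2}\ge\frac{c-Ct}{rN^2}.$$
As $N^2\le Cr$, this dominates the error when $t$ is small. For $\theta<\frac\pi{16}$ the metric is unchanged.
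\end{proof}

Fix such a $t$. Give $Y$ the metric $\bar g=e^{2t\psi}I$, with distance $\bar d$. We claim that $(M,\Lambda^{-2}g,p)$ converges to $(Y,\bar d,0)$ in the pointed Gromov-Hausdorff sense as $\Lambda\to\infty$.

The projection $M\to Y$ does not increase distances. Its image is the convex set $\{F\ge1\}$, which contains $\{u,v\ge2\}$. Over $\{r\le \Lambda\}$ the fibers are connected, because $n\geq3$, and have diameter $O(\sqrt\Lambda)$. Since $|z|=\sqrt{F-1}$ is concave, its total variation along a straight segment in this region is $O(\sqrt\Lambda)$. So such a segment has a lift whose length exceeds its $\bar g$-length by $O(\sqrt\Lambda)$.

Given $\epsilon>0$, any two points of $Y\cap\{r\le1\}$ are joined by a polygon whose $\bar g$-length is within $\epsilon$ of their distance. By compactness, we may take a bounded number of sides, with the intermediate vertices in a fixed compact subset of the interior of $Y$. Dilating these polygons by $\Lambda$ and lifting them shows that the projection changes distances over $\{r\le\Lambda\}$ by $o(\Lambda)$. This proves the claim.

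\begin{lemma}\label{lem4}
Let $y\ne0$ be a point of $Y$ with $\theta(y)=\frac{5\pi}8$. Every unit speed ray $\gamma$ of $(Y,\bar d)$ starting at $y$ satisfies $\bar g(\gamma'(0),\partial_r)<0$.
\end{lemma}

\begin{proof}
Until it meets $\partial Y$, the curve $\gamma(s)$ is a geodesic. Put $J=\bar g(\gamma',r\partial_r)$ and $L=\bar g(\gamma',\partial_\theta)$. The fields $r\partial_r$ and $\partial_\theta$ are orthogonal, and both have squared length $J^2+L^2$. The Lie derivatives of $\bar g$ along them are $2\bar g$ and $2t\psi'\bar g$. Hence
$$\frac{dJ}{ds}=1,\qquad \frac{dL}{ds}=t\psi'(\theta)\ge0,\qquad \frac{d\theta}{ds}=\frac{L}{J^2+L^2}.$$

Suppose that $J(0)\ge0$. Then $J\ge s$, so $\gamma$ does not approach the vertex. As long as $L<0$,
$$\frac d{ds}\arctan\frac J{|L|}=\frac{|L|+Jt\psi'}{J^2+L^2}\ge-\frac{d\theta}{ds}.$$
So $\theta$ decreases by at most $\frac\pi2$ during that time, and afterwards it is nondecreasing. Thus $\theta\ge\frac\pi8$, and $dL/ds$ stays between two positive constants.

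If $\gamma$ never met $\partial Y$, we would get $d\theta/ds\ge c/s$ for large $s$. This is impossible because $\theta$ is bounded. Therefore $\gamma$ reaches the edge $\theta=\alpha$. At that time $L>0$, since $\theta$ has increased and $L$ is monotone. But a shortest path cannot meet a smooth boundary transversally at an interior time. This is a contradiction.
\end{proof}

From every point $x\in M$ there is a ray along which $b_p$ increases with unit speed. It is obtained as a limit of shortest segments from $x$ to the spheres $\partial B_p(\ell)$, $\ell\to\infty$. Along some sequence $\Lambda_i\to\infty$, the functions $b_p/\Lambda_i$ converge to a $1$-Lipschitz function $b$ on $Y$ with $b(0)=0$. Passing to limits of rays, we see that $b$ has the same ray property.

Let $y$ be as in Lemma \ref{lem4}, and let $\gamma$ be such a ray from $y$. For a small fixed $s>0$ and $\tau$ near $1$,
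$$b(\tau y)\ge b(y)+s-\bar d(\tau y,\gamma(s)),$$
with equality at $\tau=1$. The derivative of the right side at $\tau=1$ is $\bar g(\gamma'(0),r\partial_r)<0$. So the restriction of $b$ to the half-line $\theta=\frac{5\pi}8$ has negative derivative wherever it is differentiable. Since it is Lipschitz and $b(0)=0$, we get $b(y)<0$.

Hence $b_p$ tends to $-\infty$ along a sequence in $M$. It tends to $+\infty$ along any ray from $p$. As $M$ has only one end, the zero set of $b_p$ is not compact. Theorem \ref{thm3} follows.
\qed

\end{document}
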